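\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\def\F{\mathbb{F}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\E{\mathbb{E}}\def\P{\mathbb{P}}
\def\cS{\mathcal{S}}\def\cF{\mathcal{F}}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\df}{def}\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\mis}{mis}\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Local Correction of Almost Coverings\\ and Flexibly Stable Kazhdan Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A group is \emph{flexibly stable} if every almost action on a finite set is close to a true action on a slightly larger set. Becker and Lubotzky introduced this notion after showing that infinite residually finite Kazhdan groups are never stable in the strict sense. Whether such a group can be flexibly stable has remained open.

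We prove flexible stability, with a linear rate, for cocompact lattices in simply connected simple $p$-adic groups of rank at least $3$ with large residue field, and for $SL_n(\F_q[t,t^{-1}])$ with $n\ge4$ and $q$ large. This gives bounded degree cocycle expanders with permutation coefficients. It also shows that certain central extensions of $p$-adic lattices, and certain simple Kac--Moody groups, are not sofic.

The main tool is a correction procedure for almost coverings. It adapts the method by which Kaufman, Kazhdan and Lubotzky proved isoperimetric inequalities for Ramanujan complexes.
\end{abstract}

\tableofcontents

\section{Introduction}

Permutations that almost satisfy the relations of a finite group are close to permutations that satisfy them exactly \cite{GR}, and the same is true for $\Z^2$ \cite{AP}. Becker and Lubotzky \cite{BL} showed that this fails for every infinite residually finite group with property (T). Their counterexample comes from deleting one point from a large transitive action. It can be repaired by putting the point back, and so they proposed a weaker notion.

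\begin{definition}
Let $\Gamma=\langle S\mid \mathcal R\rangle$ be a finite presentation. The \emph{defect} of a map $\varphi:S\to\Sym(N)$ is the number of points of $[N]$ moved by at least one relator.
\begin{enumerate}
\item $\Gamma$ is \emph{flexibly stable} if for every $\epsilon>0$ there is $\delta>0$ with the following property. For every $\varphi$ of defect at most $\delta N$ there is an action of $\Gamma$ on $[N']$, with $N\le N'\le(1+\epsilon)N$, in which each $s\in S$ agrees with $\varphi(s)$ on all but $\epsilon N$ points of $[N]$.
\item The \emph{rate is linear} if $\delta$ can be taken proportional to $\epsilon$.
\end{enumerate}
\end{definition}

Known examples include many amenable groups \cite{BLT} and surface groups \cite{LLM}. The case of Kazhdan groups, and of higher rank lattices in particular, was left open in \cite{BL}. Its interest grew when Bowen and Burton \cite{BB} showed that flexible stability of $PSL_n(\Z)$ for some $n\ge5$ would produce a non-sofic group. Gohla and Thom \cite{GT} proved a similar implication for lattices in $p$-adic symplectic groups; see also \cite{CDL}. As far as we know, no infinite residually finite Kazhdan group has been shown to be flexibly stable. We prove:

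\begin{thm}\label{thm-main}
Let $d\ge3$. The following groups are flexibly stable, with a linear rate.
\begin{enumerate}
\item Every cocompact lattice in $G(F)$, and every group which maps onto such a lattice with finite kernel. Here $F$ is a non-archimedean local field whose residue field has order $q\ge q_0(d)$, and $G$ is a simply connected, absolutely almost simple $F$-group of $F$-rank $d$.
\item Every central quotient of the simply connected split Kac--Moody group $\Lambda_A(\F_q)$. Here $A$ is a generalized Cartan matrix of size $d+1$ whose proper principal submatrices are of finite type, and $q\ge q_0(A)$.
\end{enumerate}
\end{thm}

The lattices in (1) are infinite, residually finite and Kazhdan. The groups in (2) include $SL_{d+1}(\F_q[t,t^{-1}])$.

Chapman and Lubotzky \cite{CL} translated stability into the language of high dimensional expansion. An almost action of $\pi_1(Z)$ is a $1$-cochain on $Z$ with values in $\Sym(N)$ whose coboundary is small in the Hamming metric. They raised the problem of finding bounded degree complexes in which every such cochain is close to a cocycle. We obtain these as well. In the next statement, faces are weighted by the number of chambers containing them.

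\begin{cor}\label{cor-cocycle}
Let $Z$ be a finite simplicial quotient of the Bruhat--Tits building of $G(F)$ by a torsion-free lattice as in Theorem~\ref{thm-main}(1). Let $\alpha$ be a $1$-cochain on $Z$ with values in $\Sym(N)$. Let $k$ be the average, over the triangles $uvw$, of the number of points moved by $\alpha(uv)\alpha(vw)\alpha(wu)$. Then there is a cocycle with values in $\Sym(N')$, where $N\le N'\le N+Ck$, which differs from $\alpha$ at an average of at most $Ck$ points per edge. The constant $C$ depends only on $d$.
\end{cor}

For $\F_2$ coefficients and $d=3$, this type of inequality goes back to Kaufman, Kazhdan and Lubotzky \cite{KKL}. It was extended to all dimensions by Evra and Kaufman \cite{EK}. Dinur and Meshulam \cite{DM} related its non-abelian version to coverings. Dikstein and Dinur \cite{DD} proved it for arbitrary coefficient groups with the discrete metric, and Fr\k{a}czyk and Lowe \cite{FL} did so for octonionic hyperbolic manifolds. These results need $\alpha$ to be exactly right on most triangles. An almost action may be slightly wrong on every triangle, so they do not apply to it. In another direction, cohomology vanishing gives stability in the Frobenius norm \cite{DGLT,BS}, but it relies on a linearization which the Hamming metric lacks.

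Theorem~\ref{thm-main} follows from a local criterion. A \emph{$(d,\lambda,R)$-complex} is a coloured $d$-dimensional complex whose links are $\lambda$-expanding, and whose vertex links are symmetric and simply connected in a way controlled by $R$ (Definition~\ref{def-complex}).

\begin{thm}\label{thm-criterion}
For $d\ge3$ and $R\ge1$ there is $\lambda>0$ such that every group acting properly, cocompactly and preserving colours on a simply connected $(d,\lambda,R)$-complex is flexibly stable, with a linear rate.
\end{thm}

We encode almost actions by \emph{$X$-graphs}, which are equivariant partial coverings of the $1$-skeleton of $X$. Their defect counts the triangles that fail to lift (Section~\ref{sub-almost}). The technical heart of the paper is the following contraction.

\begin{thm}\label{thm-contract}
For $d\ge3$ and $R\ge1$ there are $\lambda_0,C>0$ with the following property. Let $\Gamma$ act properly, cocompactly and preserving colours on a $(d,\lambda,R)$-complex $X$ with $\lambda\le\lambda_0$. Then for every $X$-graph $Y$ there is an $X$-graph $Y'$ with
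$$\dist(Y,Y')\le C\df(Y),\qquad \df(Y')\le C\lambda\df(Y).$$
\end{thm}

The plan of the proof is taken from \cite{KKL}. There a cochain is first corrected inside the links of vertices. Its remaining errors are sorted into thin and thick ones, and the expansion of the links is played against them. Errors that live on triangles are controlled by means of tetrahedra, one dimension above the problem itself.

Two obstacles arise with permutations. First, a correction inside a link may have to create points, as the example of \cite{BL} shows. We therefore replace locally minimal cochains by \emph{maximal sheets} over the links, and use these sheets as the points of a new graph. Second, \cite{KKL} uses the spectral gap of the whole complex to show that thick vertices are rarely adjacent. Our thick points live in $Y$, which need not be an expander. We cut them away along a level set of an almost invariant function. This step is close in spirit to Kun's theorem on sofic approximations of Kazhdan groups \cite{Kun}. We also use Gromov's cone argument \cite{Gromov,LMM}, and our way of comparing sheets is borrowed from agreement testing \cite{DK}.

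Since a flexibly stable sofic group is residually finite, we get:

\begin{cor}\label{cor-sofic}
The following finitely presented groups are not sofic.
\begin{enumerate}
\item The non-residually finite central extensions of cocompact lattices in $Sp_{2n}(\Q_p)$ constructed in \cite{DGLT}, for $n\ge4$ and $p$ large.
\item The simple groups $\Lambda_A(\F_q)/\mathrm{centre}$, for $q$ large, when the Coxeter diagram of $A$ is a $4$-cycle with labels $3,3,3,4$.
\end{enumerate}
\end{cor}

We claim no priority for the existence of non-sofic groups. We understand that an example of a different kind was announced by OpenAI in 2026.

Section~\ref{sec-notions} sets up almost coverings and sheets, and Section~\ref{sec-buildings} checks the local criterion for buildings. Section~\ref{sec-deduce} derives the stability results from Theorem~\ref{thm-contract}. That theorem is proved in Sections~\ref{sec-decode}--\ref{sec-thick}. Section~\ref{sec-sofic} deals with soficity.

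\section{Expansion and almost coverings}\label{sec-notions}

\subsection{Expansion of links}

Let $X$ be a connected, locally finite, pure $d$-dimensional simplicial complex. Its vertices are coloured by $0,\dots,d$, and each chamber (that is, $d$-face) has one vertex of each colour. For a non-empty face $\sigma$ the link $X_\sigma$ is finite. A uniformly random chamber of $X_\sigma$ induces a distribution on the faces of each colour type, and all random choices below follow these distributions. We write $X_\sigma^j$ for the vertices of colour $j$ and $\mu_j$ for their distribution. Conditioning on a vertex $a$ gives the distribution of $X_{\sigma a}$.

An \emph{$R$-cone} in a complex consists of a vertex $o$ and, for each vertex $w$, an edge path $P_w$ of length at most $R$ from $o$ to $w$, subject to one condition. For every edge $ww'$, the path $P_w\cdot ww'$ must agree, up to cancelling backtracks, with a path
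\begin{equation}\label{eq-cone}
(h_1T_1h_1^{-1})\cdots(h_rT_rh_r^{-1})\cdot P_{w'},
\end{equation}
where $r\le R$, each $h_i$ has length at most $R$, and each $T_i$ is the boundary of a triangle.

\begin{definition}\label{def-complex}
$X$ is a \emph{$(d,\lambda,R)$-complex} if the following hold.
\begin{enumerate}
\item[(M)] If $\sigma\neq\emptyset$ and $ab$ is a random edge of $X_\sigma$ of two given colours, then for all real functions $f,g$,
$$|\Cov(f(a),g(b))|\le\lambda\sqrt{\Var f(a)\,\Var g(b)}.$$
\item[(C)] Every vertex link has an $R$-cone, and its colour-preserving automorphism group is transitive on its chambers.
\end{enumerate}
\end{definition}

From now on $d\ge3$, and $\lambda$ is small in terms of $d$. Except in Sections~\ref{sec-buildings} and~\ref{sub-actions}, $X$ is a $(d,\lambda,R)$-complex and the constants in $O(\cdot)$ depend only on $d$ and $R$.

\begin{lemma}[Sampling]\label{lem-sample}
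Let $f$ be a $[0,1]$-valued function on the vertices, or on the edges, of $X_\sigma$ of a given colour type. Let $u$ be a random vertex of $X_\sigma$ of another colour. Then
$$\E\big(\E[f\mid u]-\E f\big)^2\le4\lambda^2\Var f\le4\lambda^2\,\E f .$$
In particular, $|\E[f\mid u]-\E f|\ge\eta$ with probability at most $4\lambda^2\eta^{-2}\Var f$.
\end{lemma}

\begin{proof}
It suffices to show $|\Cov(g(u),f)|\le2\lambda\sqrt{\Var g\Var f}$ and to take $g=\E[f\mid u]$. For vertices this follows from (M). For $f=f(ab)$ write
$$\Cov(g,f)=\Cov(g,\E[f\mid a])+\E\,\Cov(g,f\mid a),$$
and apply (M) in $X_\sigma$ and in the links $X_{\sigma a}$.
\end{proof}

\begin{lemma}[Dichotomy]\label{lem-dich}
Let $A$ be a set of vertices of a link $X_\sigma$ of dimension at least $1$. Let $p$ be the sum, over pairs of colours, of the probability that a random edge has exactly one end in $A$. Then $\mu_j(A)(1-\mu_j(A))\le2p$ for every $j$. If $p\le1/100$, then either $\mu_j(A)\le4p$ for all $j$, or $\mu_j(A)\ge1-4p$ for all $j$.
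\end{lemma}

\begin{proof}
By (M), $p\ge\E(1_A(a)-1_A(b))^2\ge(1-\lambda)(\Var1_A(a)+\Var1_A(b))$. This gives the first claim. The second follows from it and from $|\mu_i(A)-\mu_j(A)|\le p$.
\end{proof}

\subsection{Almost coverings}\label{sub-almost}

Let $\Gamma$ act on $X$ preserving colours, with finite stabilizers and finitely many orbits of chambers.

\begin{definition}
An \emph{$X$-graph} is a graph $Y$ with an action of $\Gamma$ and an equivariant graph map to the $1$-skeleton of $X$, such that the fibres $Y_v$ are finite and each vertex of $Y$ has at most one neighbour in each fibre.
\end{definition}

We call the vertices of $Y$ \emph{points}. If $y$ lies over $w$ and $wa$ is an edge, then $y\cdot a$ denotes the neighbour of $y$ over $a$, when it exists. Note that $y\mapsto y\cdot a$ is injective on $Y_w$.

A \emph{configuration} is a non-empty face of $X$ with some extra data, such as points over its vertices. Choose a chamber $c$ from a set of orbit representatives, with probability proportional to $1/|\Gamma_c|$. The \emph{mass} of a $\Gamma$-invariant set of configurations is the expected number of its members whose face lies in $c$. The mass of an invariant function is defined likewise, as an expected sum. By orbit counting, a mass can be computed by first choosing any non-empty face of $c$ and then completing it at random in its link. We use this without comment. All our constructions will be equivariant.

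Let $y$ lie over $w$. The pair $(y,a)$ is \emph{missing} if $y\cdot a$ does not exist. A triangle $wab$ is \emph{closed at $y$} if $y\cdot a$ and $y\cdot b$ exist and are adjacent. It is \emph{broken at $y$} if they exist and are not adjacent. Let $\mis(Y)$, $\br(Y)$ and $\df(Y)$ be the masses of the missing pairs, of the broken triangles, and of the triangles that are not closed. Then
\begin{equation}\label{eq-def}
\mis(Y)\le\df(Y)\le d\,\mis(Y)+\br(Y).
\end{equation}
We have $\df(Y)=0$ exactly when $Y$ is the $1$-skeleton of a covering of $X$.

Let $\dist(Y,Y')$ be the least mass of points and edges that must be deleted from $Y$ and $Y'$ to leave isomorphic $X$-graphs. It satisfies the triangle inequality. A deleted point or edge affects a bounded number of lifted triangles over each chamber, so
\begin{equation}\label{eq-lip}
\df(Y')\le\df(Y)+O(\dist(Y,Y')).
\end{equation}

\subsection{Notions of maximality}

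A \emph{section} over $X_\sigma$ is a set $s$ of points over vertices of $X_\sigma$, with at most one point $s(a)$ over each vertex $a$. It \emph{keeps} the edge $ab$ if $s(a)$ and $s(b)$ exist and are adjacent. Its \emph{energy} $e_\sigma(s)$ is the sum, over pairs of colours, of the probability that a random edge is not kept.

For a section $s$ over $X_v$ we write $e_{uv}(s)$ for the energy of its restriction to $X_{uv}$. If $u$ is a random vertex of $X_v$ of a given colour, Lemma~\ref{lem-sample} gives
\begin{equation}\label{eq-energy}
\E\,e_{uv}(s)\le e_v(s),\qquad \P\big(e_{uv}(s)>e_v(s)+\eta\big)=O(\lambda^2\eta^{-2}e_v(s)).
\end{equation}

The neighbours of a point $y$ over $w$ form a section $\st(y)$ over $X_w$, its \emph{star}. Distinct points over $w$ have disjoint stars. Put $m(y)=e_w(\st(y))$. The mass of $m$ is $\df(Y)$.

\begin{definition}
A \emph{sheet} at $v$ is a non-empty section $s$ over $X_v$ such that, whenever $y\in s$ lies over $a$ and $j$ is a colour of $X_{va}$, we have $y\cdot b\in s$ for at least $9/10$ of the $b\in X_{va}^j$.
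\end{definition}

Put $\delta=1/3200$, $C_0=1+80d$ and $\delta_1=\delta/C_0$.

\begin{proposition}\label{prop-sheets}
\begin{enumerate}
\item Every section $s$ over $X_v$ with $e_v(s)\le\delta$ contains a canonical sheet $s^\circ$ with $e_v(s^\circ)\le C_0e_v(s)$.
\item Distinct maximal sheets at $v$ are disjoint.
\item Let $s$ be a maximal sheet at $v$ and let $y$ lie over $w\in X_v$. If $y\cdot b\in s$ for at least $9/10$ of the $b\in X_{vw}^j$, for every colour $j$ of $X_{vw}$, then $y\in s$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Write $e=e_v(s)$ and $\mu=\sum_j\mu_j$. Let $D_0$ be the set of vertices at which more than $1/20$ of the edges to some colour are not kept. Then $\mu(D_0)\le40e$. Let $D_{n+1}$ consist of $D_0$ and of the vertices having more than $1/20$ of their neighbours of some colour in $D_n$.

Suppose $\mu(D_n)\le80e$, which is at most $1/40$. Lemma~\ref{lem-sample} gives $\mu(D_{n+1})\le\mu(D_0)+O(\lambda^2)\mu(D_n)\le80e$. So the increasing union $D$ of the $D_n$ has $\mu(D)\le80e$. The restriction $s^\circ$ of $s$ to the complement of $D$ is a sheet, and its energy is at most $e+d\mu(D)$.

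(2) Call a set $A$ of vertices of $X_v$ \emph{dense} if each of its vertices has at least $4/5$ of its neighbours of each colour in $A$. We claim that a non-empty dense set has $\mu_j(A)>1/2$ for all $j$. Such a set meets every colour. If $\mu_j(A)\le1/2$, Lemma~\ref{lem-sample} gives $\mu_i(A)\le45\lambda^2\mu_j(A)<\mu_j(A)$ for $i\ne j$. The same argument then gives $\mu_j(A)<\mu_i(A)$, which is absurd.

For two sheets, consider the set of vertices where they are defined and equal, and the set where they are defined and different. Both are dense, the second because $y\mapsto y\cdot b$ is injective. By the claim one of them is empty. So if the sheets meet, their union is a section, and hence a sheet.

(3) If $s$ had a point $y'\neq y$ over $w$, then $y\cdot b=s(b)=y'\cdot b$ for some $b$, which is impossible. So $s\cup\{y\}$ is a sheet, and it equals $s$.
\end{proof}

\section{Buildings and opposition complexes}\label{sec-buildings}

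We begin with Oppenheim's descent of spectral gaps \cite{Opp}, in the form we need.

\begin{lemma}\label{lem-trickle}
Suppose that the links of non-empty faces of $X$ are gallery connected and fall into finitely many isomorphism classes. If (M) holds for the $1$-dimensional links with a constant $\lambda'<1/d$, then it holds for all links with $\lambda=1/(1/\lambda'-d)$.
\end{lemma}

\begin{proof}
Let $\lambda_k$ be the best constant for links with $k$ colours. Connectivity gives $\lambda_k<1$. For $k\ge3$ take $f,g$ of mean $0$ and norm $1$ attaining $\lambda_k$, and let $c$ be the vertex of a third colour. The norms $x,y$ of $\E[f\mid c]$ and $\E[g\mid c]$ are at most $\lambda_k$. Conditioning on $c$,
$$\lambda_k\le\lambda_{k-1}\sqrt{(1-x^2)(1-y^2)}+xy\le\lambda_{k-1}(1-xy)+xy\le\lambda_{k-1}+(1-\lambda_{k-1})\lambda_k^2 .$$
Hence $\lambda_k\le\lambda_{k-1}(1+\lambda_k)$, that is, $1/\lambda_k\ge1/\lambda_{k-1}-1$.
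\end{proof}

Consider a finite generalized $m$-gon with $m\in\{2,3,4,6\}$ and parameters $s,t\ge q$. The square of its second singular value is at most $s+t+\sqrt{st}$ \cite{FH}. After normalization, this singular value is therefore at most $\sqrt{3/q}$.

\subsection{Bruhat--Tits buildings}

\begin{proposition}\label{prop-BT}
For $G$ and $F$ as in Theorem~\ref{thm-main}(1), the Bruhat--Tits building $X$ is a simply connected $(d,\lambda,R)$-complex with $R=R(d)$ and $\lambda=O_d(q^{-1/2})$.
\end{proposition}

\begin{proof}
We use standard facts from \cite{Tits,AB}. The building is contractible. The group $G(F)$ preserves colours and is transitive on chambers. The links are finite spherical buildings in which each panel lies in at least $q+1$ chambers. So (M) follows from Lemma~\ref{lem-trickle}, and the stabilizer of $v$ is transitive on the chambers of $X_v$.

Fix a chamber $c$ of $X_v$ and a vertex $o$ of $c$. Choose $P_w$ to be a simple path inside a minimal gallery from $c$ to $w$. Apartments are convex, so an apartment containing $c$ and an edge $ww'$ contains both $P_w$ and $P_{w'}$. This apartment is a sphere of dimension $d-1\ge2$, so the loop $P_w\cdot ww'\cdot P_{w'}^{-1}$ contracts inside it. For given $d$ there are finitely many such Coxeter complexes and finitely many such loops in each. This gives an $R(d)$-cone.
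\end{proof}

\subsection{Opposition complexes}

Let $\Lambda=\Lambda_A(\F_q)$ be as in Theorem~\ref{thm-main}(2), with $q\geq4$, and let $I=\{0,\dots,d\}$. For a proper subset $J\subset I$, let $L_J$ be the standard Levi subgroup, generated by the torus and the root groups $U_{\pm\alpha_j}$ for $j\in J$. It is the group of $\F_q$-points of a split reductive group whose root datum does not depend on $q$.

Let $X$ be the complex of pairs of opposite simplices in the twin building of $\Lambda$. Its faces of type $I\setminus J$ are the cosets of $L_J$. So $\Lambda$ is transitive on chambers, has finite stabilizers, and its centre acts trivially. The link of the face $L_J$ is the analogous complex of the group $L_J$. It is gallery connected, because $L_J$ is generated by the groups $L_{\{j\}}$.

We use the Curtis--Tits theorem in the form of \cite{AM}. Over any field with at least four elements, a split reductive group, or a split $2$-spherical Kac--Moody group, is the amalgam of its standard Levi subgroups $L_J$ with $|J|\le2$. If $A$, or the relevant submatrix, has size at least $3$, the group is then also the amalgam of all its proper standard Levi subgroups. Equivalently, the associated coset complex is connected and simply connected.

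\begin{proposition}\label{prop-KM}
$X$ is a simply connected $(d,\lambda,R)$-complex with $R=R(A)$ and $\lambda=O_d(q^{-1/2})$.
\end{proposition}

\begin{proof}
Simple connectivity was just explained. A $1$-dimensional link is the graph of opposite pairs in a generalized polygon $\Delta$ with parameters $q,q$. It is a $q(q+1)$-regular induced subgraph of the $(q+1)^2$-regular tensor product of two copies of $\Delta$. By interlacing, its normalized second singular value is at most $\frac{q+1}{q}\sqrt{3/q}$. Lemma~\ref{lem-trickle} gives (M).

For the cones, fix the colour of a vertex and consider its link along any sequence of fields $\F_q$. An ultraproduct of these links is the same coset complex over the ultraproduct field. It is therefore connected and simply connected. Connectivity shows that the diameters of the links are bounded by some $D$, since otherwise an ultraproduct would have two vertices at infinite distance. In the same way, every loop of length at most $2D+1$ is a product as in \eqref{eq-cone}, with $r$ and the lengths of the $h_i$ bounded independently of $q$. So shortest paths form an $R(A)$-cone.
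\end{proof}

\section{From local correction to flexible stability}\label{sec-deduce}

In this section we assume Theorem~\ref{thm-contract} and take $\lambda\le\min(\lambda_0,1/(2C))$.

\subsection{Coverings}

Each application of Theorem~\ref{thm-contract} at least halves the defect. All masses of sets of configurations are integer multiples of one positive number, which depends on $X$ and $\Gamma$. So the defect vanishes after finitely many steps. Summing the distances, we find for every $X$-graph $Y$ an $X$-graph $\bar Y$ with
\begin{equation}\label{eq-cover}
\df(\bar Y)=0,\qquad\dist(Y,\bar Y)\le2C\df(Y).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor-cocycle}]
The cochain $\alpha$ defines an $X$-graph with fibres $[N]$ and defect $O(k)$. The fibres of $\bar Y$ have a constant size, which is $N+O(k)$. If this size is less than $N$, add trivial copies of $X$. Extend the identifications given by the common subgraph to injections $[N]\to\bar Y_v$, and number the remaining points arbitrarily. The edges of $\bar Y$ then define the required cocycle.
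\end{proof}

\subsection{Actions}\label{sub-actions}

\begin{proof}[Proof of Theorem~\ref{thm-criterion}]
The group $\Gamma$ is finitely presented, since it acts properly and cocompactly on a simply connected complex. In this proof constants may depend on $X$, $\Gamma$ and the presentation.

Let $\varphi:S\to\Sym(N)$ have defect $k$, with permutations acting on the right. Fix a word for each $g\in\Gamma$, the empty word for $1$, and let $\varphi(g)$ be the corresponding permutation. For $T\subset\Gamma$, call $f:T\to[N]$ \emph{coherent} if
$$f(h)=f(g)\,\varphi(g^{-1}h)\quad\text{for all }g,h\in T.$$
A coherent function is determined by any one of its values. For a fixed finite $T$ and $g\in T$, all but $O(k)$ values at $g$ occur.

Let $V_0$ be a set of representatives for the orbits of vertices, and put $T_v=\{g:g^{-1}v\in V_0\}$. This set is finite and non-empty, and $T_{\gamma v}=\gamma T_v$. Let $Y_v$ be the set of coherent functions on $T_v$. For an edge $uv$, join two such functions if they are restrictions of a coherent function on $T_u\cup T_v$. With the action $(\gamma f)(g)=f(\gamma^{-1}g)$, this is an $X$-graph. There are finitely many orbits of triangles, so $\df(Y)=O(k)$.

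Take $\bar Y$ as in \eqref{eq-cover}. Since $X$ is simply connected, $\bar Y$ is a disjoint union of copies of the $1$-skeleton of $X$. The group $\Gamma$ permutes the finite set $\Omega$ of these copies. Fix $v_0\in V_0$. Evaluation at $1$ identifies $Y_{v_0}$ with all but $O(k)$ points of $[N]$. The common subgraph of $Y$ and $\bar Y$ thus gives a bijection $\omega$ between all but $O(k)$ points of $[N]$ and all but $O(k)$ points of $\Omega$.

For $s\in S$ fix a path from $v_0$ to $sv_0$. For all but $O(k)$ points $i$, there is a coherent $f$ on the union of the $T_v$ along this path with $f(1)=i$ and $f(s)=i\varphi(s)$, whose restrictions form a path in the common subgraph. The element $s^{-1}$ sends the end of this path to the point of $Y_{v_0}$ with value $i\varphi(s)$ at $1$. Hence $s^{-1}\omega(i)=\omega(i\varphi(s))$.

Add fixed points to $\Omega$ if $|\Omega|<N$, and extend $\omega$ to an injection of $[N]$. The right action $x\cdot g=g^{-1}x$ on $\Omega$ is within $O(k)$ of $\varphi$.
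\end{proof}

Theorem~\ref{thm-main} follows from Theorem~\ref{thm-criterion} and Propositions~\ref{prop-BT} and~\ref{prop-KM}. Note that the actions were not required to be faithful.

\section{Decoding in the links}\label{sec-decode}

In this section and the next, $Y$ is an $X$-graph and $\epsilon=\df(Y)$. A set of configurations is \emph{negligible} if its mass is $O(\lambda^2\epsilon)$.

If two sections $s,s'$ are both given over $X_\sigma$, their \emph{overlap} $o_\sigma^j(s,s')$ is the measure of the set of $a\in X_\sigma^j$ at which they are defined and equal.

\begin{definition}
A maximal sheet at $v$ is \emph{flat} if its energy is at most $\delta$. Let $\cS_v$ be the set of flat sheets at $v$. The \emph{decoded graph} $DY$ has fibres $\cS_v$. For an edge $uv$, the sheets $s\in\cS_u$ and $s'\in\cS_v$ are adjacent if $o^j_{uv}(s,s')>1/2$ for every colour $j$ of $X_{uv}$.
\end{definition}

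By Proposition~\ref{prop-sheets}(2), each sheet has at most one neighbour in each fibre. So $DY$ is an $X$-graph.

\begin{lemma}\label{lem-close}
The energy of the flat sheets has mass $O(\epsilon)$. Moreover $\dist(Y,DY)=O(\epsilon)$, and hence $\df(DY)=O(\epsilon)$.
\end{lemma}

\begin{proof}
The points with $m(y)>\delta_1$ have mass $O(\epsilon)$. For every other point $y$, let $\hat y$ be the maximal sheet containing $\st(y)^\circ$. Its energy is at most $C_0m(y)\le\delta$, so it is flat. It agrees with $\st(y)$ outside a set of measure at most $C_0m(y)$ in each colour. As stars are disjoint, $y\mapsto\hat y$ is injective.

Suppose that $z$ lies over a vertex of $X_v$ and belongs to no $\hat y$ with $y\in Y_v$. Then $z\cdot v$ is missing, or $m(z\cdot v)>\delta_1$, or $z$ was removed from $\st(z\cdot v)$. Such pairs $(v,z)$ have mass $O(\epsilon)$. The remaining flat sheets consist of such points, and each is defined on more than half of the link. So they have mass $O(\epsilon)$. The first claim follows.

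Let $y\in Y_u$ and $y'\in Y_v$ be adjacent, with $\hat y$ and $\hat y'$ defined. These sheets agree at $a\in X_{uv}$, unless one of them differs at $a$ from the corresponding star, or $uva$ is not closed at $y$. These exceptions have mass $O(\epsilon)$. By Markov's inequality, the edges $yy'$ for which $\hat y,\hat y'$ are not adjacent have mass $O(\epsilon)$.

We have found a common subgraph that omits mass $O(\epsilon)$ from $Y$. An edge of $DY$ outside it either meets one of the remaining sheets, or leaves some $\hat y$ in a direction in which the edge of $y$ is missing or omitted. So it omits mass $O(\epsilon)$ from $DY$ too. The last claim is \eqref{eq-lip}.
\end{proof}

The next lemma is the source of the gain. It says that whether two sections coincide can be read off in the link of a triangle. This link is non-empty because $d\ge3$.

Call an equivariant collection $\cF=(\cF_v)$ \emph{admissible} if each $\cF_v$ consists of pairwise disjoint sections over $X_v$ of energy at most $\delta$, and their energy has mass $O(\epsilon)$. The flat sheets are admissible, and so are the stars of the points with $m(y)\le\delta$.

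\begin{lemma}\label{lem-overlap}
Let $\cF,\cF'$ be admissible. Consider the configurations consisting of a triangle $uvb$ and sections $s\in\cF_u$, $s'\in\cF'_v$. Outside a negligible set of them, the overlaps $o^j_{uv}(s,s')$ and $o^k_{uvb}(s,s')$, taken over all colours $j$ of $X_{uv}$ and $k$ of $X_{uvb}$, are either all at most $1/10$ or all at least $9/10$.
\end{lemma}

\begin{proof}
By \eqref{eq-energy}, the pairs $(s,v)$ with $e_{uv}(s)>2\delta$ are negligible. Given $s,v,b$, disjointness allows at most $20d$ sections $s'$ for which one of the overlaps exceeds $1/10$. So we may discard these pairs, and likewise for $s'$.

Let $A$ be the set of vertices of $X_{uv}$ at which $s$ and $s'$ are defined and equal. An edge kept by both sections has both ends in $A$ or neither. So the quantity $p=p(s,s')$ of Lemma~\ref{lem-dich} is at most $4\delta$. Therefore the $o^j_{uv}$ are all at most $1/20$ or all at least $19/20$.

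Now fix an edge of $X_{uv}$. If a pair $(s,s')$ agrees at exactly one of its ends, then one of the two sections does not keep it. By disjointness, each section belongs to at most two such pairs. Hence
$$\sum_{s,s'}o^k_{uv}(1-o^k_{uv})\le2\sum_{s,s'}p(s,s')\le4\sum_se_{uv}(s)+4\sum_{s'}e_{uv}(s').$$
The right side has mass $O(\epsilon)$, and the left side is a sum of variances of indicator functions. By Lemma~\ref{lem-sample}, the configurations with $|o^k_{uvb}-o^k_{uv}|\ge1/20$ are negligible.
\end{proof}

\begin{proposition}\label{prop-broken}
$\br(DY)=O(\lambda^2\epsilon)$.
\end{proposition}

\begin{proof}
Let $uvw$ be a triangle and let $s_v$ be adjacent to $s_u$ and to $s_w$. Any one of these three sheets determines the other two. So, outside a negligible set, Lemma~\ref{lem-overlap} applies to all three pairs.

Fix a colour $k$ of $X_{uvw}$. The overlaps $o^k_{uvw}(s_u,s_v)$ and $o^k_{uvw}(s_v,s_w)$ are at least $9/10$. Thus $o^k_{uvw}(s_u,s_w)\ge8/10$. Hence all the $o^j_{uw}(s_u,s_w)$ are at least $9/10$, and $s_u$ is adjacent to $s_w$.
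\end{proof}

\section{Recovering the missing points}\label{sec-recover}

After one decoding, almost all of the defect comes from missing edges. We now show that decoding also restores these, provided that few points are thick.

Let $Q$ be a set of points over the vertices of $X_u$. For $y\in Q$ over $w$, let $m_Q(y)$ be the sum, over pairs of colours of $X_{uw}$, of the probability that a random triangle $wab$ of $X_u$ is not closed at $y$ in the graph induced on $Q$. Put
$$|Q|=\sum_j\E_{w\in X_u^j}|Q_w|,\qquad\Delta(Q)=\sum_j\E_{w\in X_u^j}\sum_{y\in Q_w}m_Q(y).$$
The following isoperimetric inequality is the only place where (C) is used.

\begin{lemma}\label{lem-cone}
There is $C_1=C_1(d,R)$ such that, if $Q$ contains no section of energy at most $\delta_1$, then $|Q|\le C_1\Delta(Q)$.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta(Q)$. Let $g$ be a uniformly random colour-preserving automorphism of $X_u$. It maps any given face to a random face of the same type. For $y\in Q_{go}$ define a section $s_{g,y}\subset Q$ as follows: its point over $gw$ is the end of the lift of $gP_w$ to $Q$ starting at $y$, if this lift exists.

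Fix an edge $ww'$, and let $h_i,T_i$ be as in \eqref{eq-cone}. Suppose that the translates by $g$ of $P_w\cdot ww'$, of $P_{w'}$ and of all the $h_i$ lift to $Q$ from $y$. Suppose also that each $gT_i$ is closed in $Q$ at the end of the lift of $gh_i$. Cancelling backtracks does not change the end of a lift, so $s_{g,y}$ keeps $g(ww')$.

These conditions involve at most $(R+2)^2$ steps, each along an edge or around a triangle. Lifting a path is injective. So, on average over $g$, each step is the first to fail for at most $\Delta$ starting points $y$. Averaging over $ww'$,
$$\delta_1\,\E_g|Q_{go}|\le\E_g\sum_{y\in Q_{go}}e_u(s_{g,y})\le d^2(R+2)^2\Delta .$$
The average fibre sizes of $Q$ in two colours differ by at most $\Delta$, and the lemma follows.
\end{proof}

Put
$$t=\min\Big(\delta,\ \frac1{4C_1(1+4d)}\Big).$$
A point $y$ is \emph{thin} if $m(y)\le t$, and \emph{thick} otherwise.

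\begin{proposition}\label{prop-recover}
If the thick points of $Y$ have mass $\kappa$, then $\df(DY)=O(\kappa+\lambda^2\epsilon)$.
\end{proposition}

\begin{proof}
We start with a sampling observation. Let $s\in\cS_u$ be defined at $b$, and let $j$ be a colour of $X_{ub}$. The probability that $s(b)\cdot a\notin s$, for $a\in X^j_{ub}$, is at most $1/10$. These probabilities have mass $O(\epsilon)$ by Lemma~\ref{lem-close}. Lemma~\ref{lem-sample}, applied in $X_{ub}$, therefore gives the following.

\smallskip
$(*)$ \emph{Outside a negligible set of configurations $(u,b,v,s)$, we have $s(b)\cdot a\in s$ for at least $4/5$ of the $a\in X^j_{ubv}$, for every colour $j$ of $X_{ubv}$.}
\smallskip

\emph{Step 1: almost every point lies in a flat sheet.} Let $Q^u$ be the set of points over $X_u$ that lie in no flat sheet at $u$. Let $U$ be the mass of the pairs $(u,y)$ with $y\in Q^u$. We claim that $U=O(\kappa+\lambda^2\epsilon)$.

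A section of energy at most $\delta_1$ contains a sheet of energy at most $\delta$, and so it meets a flat sheet. Thus $Q^u$ contains no such section. By Lemma~\ref{lem-cone},
\begin{equation}\label{eq-U}
U\le C_1\cdot\big(\text{mass of }m_{Q^u}(y)\big).
\end{equation}

Let $y\in Q^u$ lie over $w$. A triangle of $X_u$ that is closed at $y$ in $Y$, but not in $Q^u$, passes through a point of a flat sheet. Hence
\begin{equation}\label{eq-mQ}
m_{Q^u}(y)\le e_{uw}(\st(y))+d\sum_i\P_{b\in X^i_{uw}}\big(y\cdot b\text{ lies in a flat sheet at }u\big).
\end{equation}

Call $b\in X_{uw}$ \emph{thick for $(u,y)$} if, for some colour $j$ of $X_{uwb}$, the triangle $wba$ fails to be closed at $y$ for more than half of the $a\in X^j_{uwb}$. By Markov's inequality, the thick $b$ have total measure at most $4e_{uw}(\st(y))$.

Suppose that $y$ is thin, that $b$ is not thick, and that $z=y\cdot b$ lies in $s\in\cS_u$. Suppose also that $(u,b,w,s)$ is not exceptional in $(*)$. For $a\in X^j_{uwb}$ we have $y\cdot a=z\cdot a$ with probability at least $1/2$, and $z\cdot a\in s$ with probability at least $4/5$. So $o^j_{uwb}(s,\st(y))\ge3/10$. Unless this configuration is exceptional in Lemma~\ref{lem-overlap}, all the overlaps $o^j_{uw}(s,\st(y))$ are at least $9/10$. Then $y\in s$ by Proposition~\ref{prop-sheets}(3), which contradicts $y\in Q^u$.

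So for thin $y$, only the thick $b$ and a negligible set of configurations contribute to the sum in \eqref{eq-mQ}. By \eqref{eq-energy}, a thin $y$ has $e_{uw}(\st(y))\le2t$ outside a negligible set of pairs $(u,y)$. The thick points contribute $O(\kappa)$. Now \eqref{eq-U} gives
$$U\le C_1(1+4d)\cdot2t\cdot U+O(\kappa+\lambda^2\epsilon)\le\tfrac12U+O(\kappa+\lambda^2\epsilon),$$
which proves the claim.

\emph{Step 2: sheets that meet are adjacent.} Let $uvb$ be a triangle, and let $s\in\cS_v$ and $s'\in\cS_u$ contain the same point $z$ over $b$. Outside a negligible set, $(*)$ holds for both sheets. Then both agree with $\st(z)$ on at least $4/5$ of $X^j_{uvb}$, so $o^j_{uvb}(s,s')\ge3/5$. By Lemma~\ref{lem-overlap}, outside another negligible set, $s$ and $s'$ are adjacent in $DY$.

\emph{Step 3: few edges of $DY$ are missing.} Let $s\in\cS_v$ have no neighbour over $u$. By \eqref{eq-energy} we may assume $e_{uv}(s)\le2\delta$. Then $s(b)$ exists for more than half of the $b\in X_{uv}$ of any colour. For each such $b$, either $s(b)\in Q^u$, or the configuration is exceptional in Step 2. Each point lies in at most one sheet of $\cS_v$, so
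$$\mis(DY)=O(U+\lambda^2\epsilon)=O(\kappa+\lambda^2\epsilon).$$
Together with \eqref{eq-def} and Proposition~\ref{prop-broken}, this completes the proof.
\end{proof}

\section{Removing the thick points}\label{sec-thick}

Markov's inequality bounds the mass of the thick points only by $\df(Y)/t$, and deleting them may make their neighbours thick. We show that, when few triangles are broken, a suitable larger set can be deleted without this effect.

\begin{proposition}\label{prop-thick}
Let $Y$ be an $X$-graph with $\df(Y)=O(\epsilon)$ and $\br(Y)=O(\lambda^2\epsilon)$, for some $\epsilon\ge0$. Then $Y$ has an induced $X$-subgraph $Y^*$ such that $\dist(Y,Y^*)=O(\epsilon)$ and the thick points of $Y^*$ have mass $O(\lambda\epsilon)$.
\end{proposition}

\begin{proof}
Put $\eta=\min(1/200,\,t/(16d^2))$. The colour of a point is the colour of the vertex below it. Let $\mathcal G$ be the set of points of colour $0$ with $m(y)\le\eta$. The other points of colour $0$ have mass $O(\epsilon)$.

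\emph{Step 1: an almost invariant function.} For a point $y$ of non-zero colour over $v$, put
$$\rho(y)=\P_{w\in X_v^0}\big(y\cdot w\text{ is missing or is not in }\mathcal G\big).$$
The mass of $\rho$ is $O(\epsilon)$. Let $\rho(y\mid v')$ be the same probability for $w\in X^0_{vv'}$, where $v'$ also has non-zero colour. By Lemma~\ref{lem-sample}, the mass of $(\rho(y\mid v')-\rho(y))^2$ is $O(\lambda^2\epsilon)$.

Let $y'=y\cdot v'$. If the triangle $vv'w$ is broken neither at $y$ nor at $y'$, then $y\cdot w$ and $y'\cdot w$ are equal or both missing. So $|\rho(y\mid v')-\rho(y'\mid v)|$ has mass $O(\br(Y))$. Therefore $(\rho(y)-\rho(y'))^2$ has mass $O(\lambda^2\epsilon)$, over the edges $yy'$ between points of non-zero colours.

The edges with $\max(\rho(y),\rho(y'))>\eta$ have mass $O(\epsilon)$. By Cauchy--Schwarz, $|\rho(y)-\rho(y')|$ has mass $O(\lambda\epsilon)$ on these edges. A uniformly random $\tau\in[\eta,2\eta]$ separates $\rho(y)$ from $\rho(y')$ only on such edges, and with probability at most $|\rho(y)-\rho(y')|/\eta$. So there is a $\tau\in[\eta,2\eta]$ for which the sets
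$$K=\{y:\rho(y)\le\tau\},\qquad K'=\{y:\rho(y)>\tau\}$$
are joined by edges of mass $O(\lambda\epsilon)$. The mass of $K'$ is $O(\epsilon)$.

\emph{Step 2: the points of colour $0$.} For $y\in\mathcal G$ over $w$, let
$$A_y=\{a\in X_w:y\cdot a\in K\},\qquad B_y=\{a\in X_w:y\cdot a\in K'\}.$$
Let $\beta(y)$ be the sum, over pairs of colours, of the probability that a random edge of $X_w$ joins $A_y$ to $B_y$. Such an edge gives either an edge between $K$ and $K'$ or a broken triangle. So $\beta$ has mass $O(\lambda\epsilon)$. Discard the points with $\beta(y)>\eta$; they have mass $O(\lambda\epsilon)$.

For the other points of $\mathcal G$, Lemma~\ref{lem-dich} applies to $A_y$ with $p\le\beta(y)+m(y)\le2\eta$. Call $y$ \emph{inner} if $\mu_j(A_y)\ge1-8\eta$ for all $j$, and \emph{outer} if $\mu_j(A_y)\le8\eta$ for all $j$.

An outer point has $\mu_j(B_y)\ge1-9\eta>1/2$ for all $j$. Since $K'$ has mass $O(\epsilon)$, so do the outer points. Let $y$ be outer and let $i\ne j$ be non-zero colours. By Lemma~\ref{lem-sample}, the vertices of $X^i_w$ having less than $1/4$ of their neighbours of colour $j$ in $B_y$ have measure at most $16\lambda^2$. Hence
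$$\mu_i(A_y)\le4\beta(y)+16\lambda^2 .$$
It follows that the edges between $K$ and the outer points have mass $O(\lambda\epsilon)$.

Let $Y^*$ be induced on $K$ and the inner points. Then $\dist(Y,Y^*)=O(\epsilon)$.

\emph{Step 3: almost all points of $Y^*$ are thin.} We claim that there is a function $h\ge0$ of mass $O(\lambda\epsilon)$ such that every $y\in Y^*$ lacks a neighbour in $Y^*$ for at most a fraction $8\eta+h(y)$ of the vertices of each colour in its link.

For inner points this holds by definition. Let $y\in K$ lie over $v$. In colour $0$, a fraction at least $1-2\eta$ of the directions lead to $\mathcal G$. Those leading to discarded or outer points are accounted for by $h$, by Step 2.

Now take a colour $i\ne0$. Edges from $y$ to $K'$ are accounted for by $h$, by Step 1. It remains to bound the probability that $y\cdot u$ is missing in $Y$. Choose a random edge $uw$ of $X_v$ with colours $i,0$. If $y\cdot u$ is missing, then one of the following holds.
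\begin{itemize}
\item $y\cdot w$ is missing or is not in $\mathcal G$. This has probability $\rho(y)\le2\eta$.
\item $z=y\cdot w\in\mathcal G$ and $z\cdot u$ is missing. For $u\in X^i_w$, the probability that $z\cdot u$ is missing is at most $m(z)\le\eta$. By Lemma~\ref{lem-sample}, it is at most $2\eta$ for $u\in X^i_{vw}$, except for pairs $(z,v)$ of mass $O(\lambda^2\epsilon)$.
\item $z=y\cdot w$ and $z\cdot u$ exist. Then the triangle $wvu$ is broken at $z$. These configurations have mass $O(\lambda^2\epsilon)$.
\end{itemize}
This proves the claim.

A triangle that is not closed at $y$ in $Y^*$ either has a missing edge at $y$ in $Y^*$, or is broken at $y$ in $Y$. So the energy of the star of $y$ in $Y^*$ is at most $8d^2\eta+h'(y)\le t/2+h'(y)$, where $h'$ has mass $O(\lambda\epsilon)$. Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-contract}]
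Let $\epsilon=\df(Y)$. By Lemma~\ref{lem-close} and Proposition~\ref{prop-broken}, the graph $DY$ satisfies the hypotheses of Proposition~\ref{prop-thick}. The resulting graph $(DY)^*$ has defect $O(\epsilon)$ by \eqref{eq-lip}, and its thick points have mass $O(\lambda\epsilon)$.

Put $Y'=D\big((DY)^*\big)$. Proposition~\ref{prop-recover} gives $\df(Y')=O(\lambda\epsilon)$. Each of the three operations moved the graph by a distance $O(\epsilon)$. All the implied constants depend only on $d$ and $R$.
\end{proof}

\section{Flexible stability and soficity}\label{sec-sofic}

A finitely presented group is \emph{sofic} if there are maps $\varphi_n:S\to\Sym(N_n)$ of defect $o(N_n)$ under which every word that is non-trivial in the group moves $(1-o(1))N_n$ points. If the group is also flexibly stable, then such a word acts non-trivially in the nearby true actions for large $n$. The group is then residually finite.

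\begin{proof}[Proof of Corollary~\ref{cor-sofic}]
(1) De Chiffre, Glebsky, Lubotzky and Thom \cite{DGLT}, following Deligne, construct for $n\ge4$ and all large $p$ a central extension, with finite kernel, of a cocompact lattice in $Sp_{2n}(\Q_p)$. They show that it is not residually finite. By Theorem~\ref{thm-main}(1) it is flexibly stable when $p$ is large, so it is not sofic.

(2) The proper subdiagrams of the given diagram are of finite type, and its Coxeter group is irreducible and neither finite nor affine. By the simplicity theorem of Caprace and R\'emy \cite{CR}, the infinite group $\Lambda_A(\F_q)/\mathrm{centre}$ is simple for large $q$. So it is not residually finite, while Theorem~\ref{thm-main}(2) shows that it is flexibly stable.
\end{proof}

\begin{remark}
The proof needs tetrahedra, and it needs finite links with small $\lambda$. It therefore says nothing about rank $2$, about small residue fields, or about lattices in real Lie groups. In particular it does not decide whether $SL_n(\Z)$ is flexibly stable.
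\end{remark}

\end{document}
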